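\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Line-tied equilibria and Parker's problem]{Nonlinear stability of line-tied magnetic equilibria and Parker's problem}
\author{Claude}
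\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider three-dimensional magnetic fields anchored in two conducting plates. We prove that every field close to a strictly stable equilibrium relaxes, under the viscous magnetic relaxation flow, to a smooth equilibrium with the same topology. No symmetry or triviality of the braid formed by the field lines is assumed. In particular, every small smooth displacement of the footpoints of a uniform field is realized by a smooth force-free field. Thus Parker's hypothesis that small perturbations generically produce current sheets fails near every strictly stable line-tied equilibrium.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of a magnetic field frozen into a very viscous, perfectly conducting fluid. The fluid fills the slab $\Om:=\T^2\times(0,1)$ and adheres to the plates $\{x_3=0\}$ and $\{x_3=1\}$. When inertia is neglected, the field $B$, the current $J:=\curl B$, the velocity $u$ and the pressure $p$ obey the \emph{magnetic relaxation equations}
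\begin{equation}\label{MR}
\begin{cases}
\pa_tB=\curl(u\times B),\quad \Div B=0 &\text{in }\Om,\\
-\Delta u+\nabla p=J\times B &\text{in }\Om,\\
u=0&\text{on }\pa\Om.
\end{cases}
\end{equation}
We treat at the same time two ways of closing the system:
\[
\text{(I)}\quad \Div u=0,\qquad\qquad\text{(C)}\quad p=0.
\]
The incompressible model (I) belongs to the program of Arnold and Moffatt \cite{Ar,Mo} for producing equilibria with prescribed topology. Its rest points solve $J\times B=\nabla p$. Compressible, pressureless models such as (C) describe a tenuous plasma, see \cite{BM}. The rest points of (C) are the \emph{force-free} fields, $J\times B=0$.

In both cases the magnetic energy $\frac12\int_\Om|B|^2$ decreases and the field lines are carried by the fluid. We consider fields with $B_3>0$. Their lines run from one plate to the other, and their endpoints do not move. The field is said to be \emph{line-tied}, and the braid formed by its lines is conserved.

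In 1972 Parker \cite{Pa72} argued that this constraint is in general incompatible with smooth force balance. According to his hypothesis, if an equilibrium such as the uniform field $e_3$ is subjected to a generic small perturbation, for instance by shuffling the endpoints of its lines, then it does not relax to a smooth equilibrium. It develops instead tangential discontinuities, or \emph{current sheets}. This is the basis of his theory of the heating of the solar corona \cite{Pa94}. Whether the hypothesis holds is known as \emph{Parker's problem}. We refer to \cite{PH} for a review of the long debate on it.

We show that the hypothesis is false near every equilibrium which is \emph{strictly stable}, that is, whose second variation is positive in the sense of the classical energy principle \cite{BFKK}. The uniform field is strictly stable, and so is every current-free field with $B_3>0$.

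\medskip
\noindent{\bf Main Result.} {\em Let $B_*$ be a smooth strictly stable equilibrium with positive vertical component. If $B_0$ is any smooth divergence-free field sufficiently close to $B_*$, then the solution of \eqref{MR} starting from $B_0$ is global. It converges in $C^\infty(\overline\Om)$, faster than any power of $t$, to a smooth equilibrium, which is the image of $B_0$ under a smooth diffeomorphism fixing the plates pointwise.}
\medskip

\noindent The precise statement is Theorem~\ref{main}. The limit is in general different from $B_*$, since it carries the braid of $B_0$. As a consequence we obtain a static result that does not refer to any relaxation model: \emph{every smooth diffeomorphism of $\T^2$ close to the identity is the field line map of a smooth force-free field} (Theorem~\ref{static}).

Let us compare this with earlier work. Formal expansions, linearized calculations and numerical experiments pointing against Parker's hypothesis were given in \cite{vB,ZL,CS}, among others, and special equilibria with a continuous symmetry were opposed to it in \cite{Bo}. In the approximation of very distant plates, the force-free equation reduces to the planar Euler equation with $x_3$ as time \cite{vB}, and for this reduced model the static statement follows from the work of Ebin and Marsden \cite{EM}. The full equation is of mixed elliptic-hyperbolic type. Smooth solutions without symmetry were constructed by Bineau \cite{Bi} and Alber \cite{Al}, who prescribe boundary values of the current and not the connectivity of the lines.

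The closest dynamical result is due to Tan and Wang \cite{TW}. They prove the asymptotic stability of a uniform field crossing a slab for viscous non-resistive magnetohydrodynamics, inertia included. There the initial field is a deformation of the uniform one with fixed endpoints, so that the braid is trivial and the limit is known in advance. Without line-tying the picture is different. For relaxation equations on the torus, Beekie, Friedlander and Vicol \cite{BFV} prove the stability of a constant field in two dimensions, but find three-dimensional solutions whose current grows without bound. In toroidal domains, Enciso and Peralta-Salas \cite{EP} find a locally generic set of fields that are not topologically equivalent to any smooth equilibrium. To our knowledge, no open set of three-dimensional fields was previously known to relax to smooth nontrivial equilibria.

Our strategy is the one introduced by Acerbi, Fusco, Julin and Morini \cite{AFJM} for the Mullins--Sekerka and surface diffusion flows. They observe that the time derivative of the dissipation is, to leading order, minus twice the second variation evaluated at the velocity. They then show that the second variation stays positive near a strictly stable critical point, that the invariance of the energy keeps the velocity away from the null directions, and they conclude by a stopping time argument. This scheme does not require the limit to be known, which makes it suitable for Parker's problem, where the existence of a smooth limit is the issue. For \eqref{MR} the basic identity reads
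\begin{equation}\label{idintro}
\frac{d}{dt}\,\frac12\int_\Om|\nabla u|^2\,dx=-W_B(u,u),
\end{equation}
where $W_B$ is the second variation of the magnetic energy. The role played in \cite{AFJM} by translations is taken, in case (C), by the infinite-dimensional space of motions along the field lines.

The new difficulty is that $W_B$ is not elliptic. It controls the $L^2$-norm of the relevant part of $u$, but not the dissipation, and the flow has no smoothing effect. By interpolation, \eqref{idintro} still gives fast decay if the $H^m$-norm of $B$ grows much more slowly than $t^{m/2}$. Balancing decay of low norms against bounds on high norms is a familiar device, see \cite{GT,TW}. It was combined with the second derivative of the energy, for stratified fluids, by Park \cite{Park}. The heart of our proof is the bound
\begin{equation}\label{growthintro}
\|B(t)\|_{H^m}\le C_m(1+t)^{16},
\end{equation}
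with an exponent independent of $m$. To obtain it we freeze the field on a time interval $[T,T^2]$ and smooth it at the scale $T^{-1/4}$, in the spirit of the Nash--Moser iteration \cite{Mos}. For the frozen linear problem, horizontal derivatives are estimated in coordinates that straighten the field lines. Vertical derivatives are damped because the field crosses the plates, as was observed for a uniform field in \cite{TW}.

Our results do not cover inertia. They also leave open whether strong braiding, far from all stable equilibria, can force current sheets.

The paper is organized as follows. Section~\ref{sec:var} introduces the second variation and strict stability. Section~\ref{sec:main} contains the main theorem and derives it from a few auxiliary results. Section~\ref{sec:static} gives the static consequences. The auxiliary results are proved in Section~\ref{sec:proofs}.

\section{The magnetic energy and its first and second variations}\label{sec:var}

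We write $\|\cdot\|_k$ for the norm of $H^k(\Om)$, so that $\|\cdot\|_0$ is the $L^2$-norm, and $\|\cdot\|_\infty$ for the supremum norm. Smooth means of class $C^\infty(\overline\Om)$, and spatial integrals are over $\Om$. The subscript $h$ denotes horizontal components or derivatives. We set $(\nabla u)_{ij}=\pa_ju_i$ and take the divergence of a matrix row by row. The space of velocities is
\[
\V:=\{\xi\in H^1_0(\Om;\R^3):\Div\xi=0\}\ \text{ in case (I)},\qquad
\V:=H^1_0(\Om;\R^3)\ \text{ in case (C)}.
\]
All pressures have zero mean in case (I) and vanish in case (C).

We use the classical estimates for the Stokes and Laplace operators \cite{ADN,Te}: if $y\in H^1_0$ solves $-\Delta y+\nabla\pi=\Div\Theta+g$, then for all $k\ge0$
\begin{equation}\label{stokes}
\|y\|_{k+1}+\|\pi\|_k\le C_k\big(\|\Theta\|_k+\|g\|_{(k-1)_+}+\|\Div y\|_k\big),
\end{equation}
where the last term is omitted in case (C). We also use Moser's inequalities, which follow from the Gagliardo--Nirenberg inequalities (see \cite{Mos} and \cite[Chapter 13]{Ta}):
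\begin{equation}\label{moser}
\begin{gathered}
\|fg\|_k\le C\big(\|f\|_\infty\|g\|_k+\|f\|_k\|g\|_\infty\big),\qquad
\|\Phi(f)\|_k\le C(1+\|f\|_k),\\
\|f\circ X^{\pm1}\|_k\le C\big(\|f\|_k+\|\nabla f\|_\infty\|X-\id\|_k\big).
\end{gathered}
\end{equation}
Here $\Phi$ is smooth near a fixed compact set containing the range of $f$, and $X$ is a diffeomorphism of $\overline\Om$ with $\|X-\id\|_{C^1}\le\frac12$.

If $\Div B=0$, then $J\times B=\Div\sigma(B)$, where $\sigma(B):=B\otimes B-\frac12|B|^2I$. Hence the velocity and the pressure determined by $B$ through \eqref{MR} satisfy
\begin{equation}\label{uB}
\|u\|_{k+1}+\|p\|_k\le C_k\|B\|_\infty\|B\|_k .
\end{equation}
For $k\geq2$ the map $B\mapsto(u,p)$ is Lipschitz from bounded subsets of $H^k$ to $H^{k+1}\times H^k$.

An orientation preserving diffeomorphism $X$ acts on vector fields by
\[
(X_\sharp B)\circ X:=\frac{\nabla X\,B}{\det\nabla X}.
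\]
This action preserves the condition $\Div B=0$ and maps field lines to field lines. The first equation of \eqref{MR} says that $B(t)=X(t)_\sharp B(0)$, where $X(t)$ is the flow of $u$.

\begin{definition}
A smooth field $B$ is \emph{admissible} if $\Div B=0$ and $B_3>0$ in $\overline\Om$. A \emph{deformation} is a smooth diffeomorphism of $\overline\Om$ which fixes $\pa\Om$ pointwise, preserves volume in case (I), and is joined to the identity by a continuous path of such maps. Two fields are \emph{topologically equivalent} if one is the image of the other under a deformation.
\end{definition}

Let $E(B):=\frac12\int|B|^2$ and set
\begin{equation}\label{QW}
\begin{gathered}
Q_B\xi:=\curl(\xi\times B)=B\cdot\nabla\xi-\xi\cdot\nabla B-B\Div\xi,\\
W_B(\xi,\vphi):=\int Q_B\xi\cdot(Q_B\vphi+J\times\vphi).
\end{gathered}
\end{equation}
For smooth $\xi$ and $\vphi\in H^1_0$, an integration by parts gives
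\begin{equation}\label{force}
W_B(\xi,\vphi)=-\int(\curl q\times B+J\times q)\cdot\vphi,\qquad q:=Q_B\xi.
\end{equation}
Therefore, if $X_s$ is the flow of a smooth $\xi\in\V$, then
\[
\frac{d}{ds}E((X_s)_\sharp B)\Big|_{s=0}=-\int(J\times B)\cdot\xi,\qquad
\frac{d^2}{ds^2}E((X_s)_\sharp B)\Big|_{s=0}=W_B(\xi,\xi).
\]
In case (C) the space $\V$ contains the fields $\psi B$ with $\psi\in H^1_0(\Om)$. They do not change $B$, and both variations vanish on them. Accordingly we set
\[
\Pi_B\xi:=\xi\ \text{ in case (I)},\qquad \Pi_B\xi:=\xi\times B\ \text{ in case (C)}.
\]

\begin{definition}\label{def:stable}
An admissible field $B$ is an \emph{equilibrium} if $\int(J\times B)\cdot\xi=0$ for all $\xi\in\V$. An equilibrium is \emph{strictly stable} if there is $c>0$ such that
\[
W_B(\xi,\xi)\ge c\|\Pi_B\xi\|_0^2\qquad\text{for all }\xi\in\V.
\]
\end{definition}

\begin{remark}\label{examples}
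Let $B$ be admissible and $A\in H^1_0(\Om;\R^3)$. From the identity
\[
\int e^{-kx_3}B\cdot\nabla|A|^2=k\int e^{-kx_3}B_3|A|^2,
\]
with $k$ large, we obtain a Poincar\'e inequality along the field lines:
\begin{equation}\label{poinc}
|B\cdot\nabla A|\le g+C|A|\quad\Longrightarrow\quad\|A\|_0\le C'\|g\|_0 .
\end{equation}
For $\xi\in\V$ it applies to $A=\Pi_B\xi$ with $g=C|Q_B\xi|$. In case (I) this is clear from \eqref{QW}. In case (C) we have $A\cdot B=0$, and thus $\curl A\times B=B\cdot\nabla A+(\nabla B)^TA$. It follows that every admissible field with $J=0$ is strictly stable.

In case (I) an equilibrium satisfies $B\cdot\nabla B=\nabla P$, with $P:=p+\frac12|B|^2$. The force in \eqref{force} then equals $(B\cdot\nabla)^2\xi-\nabla^2P\,\xi$ up to a gradient, so that
\[
W_B(\xi,\xi)=\int|B\cdot\nabla\xi|^2+\nabla^2P\,\xi\cdot\xi .
\]
For instance, all sheared fields $(0,B_2(x_1),B_3(x_1))$ with $B_3>0$ are strictly stable in case (I), however large their current.
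\end{remark}

Away from equilibrium it is convenient to modify $W_B$ so that it depends only on $Q_B$ and $\Pi_B$. We set
\[
K_B:=J\ \text{ in case (I)},\qquad K_B:=\frac{J\cdot B}{|B|^2}\,B\ \text{ in case (C)},
\]
and
\[
\widetilde W_B(\xi,\vphi):=\int Q_B\xi\cdot(Q_B\vphi+K_B\times\vphi).
\]
If $u$ is the velocity determined by $B$, then in case (C)
\begin{equation}\label{JK}
J-K_B=\frac{B\times(J\times B)}{|B|^2}=-\frac{B\times\Delta u}{|B|^2}.
\end{equation}
In particular, $\widetilde W_B=W_B$ at an equilibrium. The next lemma is the analogue of the persistence of positivity in \cite[Section 2]{AFJM}. It is proved in Section~\ref{sec:proofs}.

\begin{lemma}\label{persist}
Let $B_*$ be a strictly stable equilibrium. There are $\e_0,c_0\in(0,1)$ such that every smooth divergence-free $B$ with $\|B-B_*\|_4\le2\e_0$ satisfies $B_3\ge c_0$ and
\[
\widetilde W_B(\xi,\xi)\ge c_0\big(\|Q_B\xi\|_0^2+\|\Pi_B\xi\|_0^2\big)\qquad\text{for all }\xi\in\V.
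\]
\end{lemma}

\section{Nonlinear stability for the magnetic relaxation flow}\label{sec:main}

The local theory for \eqref{MR} is standard, because $u$ is one derivative smoother than $B$ and vanishes on $\pa\Om$. We recall the argument in Section~\ref{sec:proofs}.

\begin{proposition}[Local existence and continuation]\label{local}
For every smooth divergence-free $B_0$, problem \eqref{MR} has a unique maximal smooth solution with initial datum $B_0$. The solution can be continued as long as $\|B(t)\|_3$ remains bounded.
\end{proposition}

\begin{theorem}[Main result]\label{main}
In either case \emph{(I)} or \emph{(C)}, let $B_*$ be a strictly stable equilibrium and let $M>0$. There is $\delta>0$ with the following property. Let $B_0$ be a smooth divergence-free field such that
\[
\|B_0\|_{100}\le M\qquad\text{and}\qquad\|B_0-B_*\|_0\le\delta.
\]
Then the solution of \eqref{MR} with initial datum $B_0$ exists for all $t\ge0$. There are a smooth strictly stable equilibrium $B_\infty$ and a deformation $X_\infty$ such that $B_\infty=(X_\infty)_\sharp B_0$ and, for all $k,\ell\in\mathbb N$,
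\begin{equation}\label{rate}
\|B(t)-B_\infty\|_k+\|u(t)\|_k+\|X(t)-X_\infty\|_k\le C(1+t)^{-\ell},
\end{equation}
where $X(t)$ is the flow of $u$ and $C$ depends on $k$, $\ell$ and the data. Moreover, $\sup_{t\ge0}\|B(t)-B_*\|_4\to0$ as $\delta\to0$.
\end{theorem}

We have made no attempt to optimize the exponent $100$. The proof rests on four auxiliary results, which we state now and prove in the last section. From here on $B_*$ is fixed, $\e_0$ is given by Lemma~\ref{persist}, and constants may depend on $B_*$.

\begin{lemma}[Energy identities]\label{identities}
Every smooth solution of \eqref{MR} satisfies
\[
\frac{d}{dt}E(B)=-\|\nabla u\|_0^2,\qquad\frac{d}{dt}\,\frac12\|\nabla u\|_0^2=-W_B(u,u).
\]
\end{lemma}

\begin{lemma}[The velocity is transversal to the null directions]\label{transversal}
Let $B$ be smooth and divergence-free, with $\|B-B_*\|_4\le\e_0$. Then its velocity satisfies $\|u\|_1\le C\|\Pi_Bu\|_1$.
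\end{lemma}

For $\xi\in H^1_0(\Om;\R^3)$, not necessarily in $\V$, define $L_B\xi\in\V$ by
\begin{equation}\label{defL}
\int\nabla(L_B\xi):\nabla\vphi=\widetilde W_B(\xi,\vphi)\qquad\text{for all }\vphi\in\V.
\end{equation}
What matters in the next estimate is that the power of $t$ does not depend on $m$.

\begin{proposition}[The frozen linear flow]\label{linear}
Let $m\ge1$ be an integer and let $A,\mu\ge1$. Let $B$ be smooth and divergence-free, with
\[
\|B-B_*\|_4\le2\e_0,\qquad\|B\|_{4+j}\le A\mu^j\quad\text{for }0\le j\le m.
\]
Then $L_B$ is bounded on $H^{m+1}\cap H^1_0$, and for all $\xi$ in this space and all $t\ge0$
\[
\|e^{-tL_B}\xi\|_{m+1}\le C(1+t)^{5/2}\big(\|\xi\|_{m+1}+\mu^m\|\xi\|_1\big),
\]
where $C$ depends only on $m$, $A$ and $B_*$.
\end{proposition}

\begin{proposition}[Growth of high norms]\label{growth}
For every integer $m\ge100$ there is $\tau_m\ge2$, depending only on $m$ and $B_*$, with the following property. Let $\tau_m\le T\le T'\le T^2$, and let $B$ be a smooth solution on $[T,T']$ such that $\|B(T)\|_{100}\le T^{16}$ and
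\[
\|B(t)-B_*\|_4\le\e_0,\qquad\|u(t)\|_5\le t^{-\frac m4-1}\qquad\text{for all }t\in[T,T'].
\]
Then $\|B(t)\|_m\le T^8\|B(T)\|_m$ for all $t\in[T,T']$.
\end{proposition}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
The system is autonomous, so we may prescribe the initial datum at a time $t_0\ge\max\{M,\tau_{100}\}$. We shall choose first $t_0$ large and then $\delta$ small.

\medskip
\noindent{\bf Step 1.} {\it (Decay of the dissipation under a polynomial bound)} Let $m\ge100$ and $A\ge1$. Assume that $\|\nabla u(t_0)\|_0^2\le At_0^{33-m}$ and that on an interval $[t_0,\bar t)$
\begin{equation}\label{hyp1}
\|B(t)-B_*\|_4\le\e_0,\qquad\|u(t)\|_5\le t^{-1},\qquad\|B(t)\|_m\le At^{16}.
\end{equation}
We claim that on this interval
\begin{equation}\label{decay}
\|u(t)\|_1\le Ct^{-\frac{m-33}2},\qquad\|u(t)\|_5\le Ct^{-\frac{m-37}2},
\end{equation}
with $C$ depending only on $m$, $A$ and $B_*$.

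Set $y:=\|\nabla u\|_0^2$. By \eqref{JK},
\[
|W_B(u,u)-\widetilde W_B(u,u)|\le C\|u\|_5\|u\|_0\|Q_Bu\|_0 .
\]
Lemmas~\ref{identities} and \ref{persist} and Young's inequality then give
\[
y'\le-c_0\|\Pi_Bu\|_0^2+C_1\|u\|_5^2\,y.
\]
By \eqref{moser} and \eqref{uB} we have $\|\Pi_Bu\|_m\le Ct^{16}$. Hence Lemma~\ref{transversal} and interpolation yield
\[
y\le C\|\Pi_Bu\|_1^2\le C\|\Pi_Bu\|_0^{2\frac{m-1}m}\,t^{\frac{32}m}.
\]
The function $z(t):=y(t)\exp\big(-C_1\int_{t_0}^t\|u\|_5^2\,ds\big)$ is comparable with $y$ by \eqref{hyp1}, and it satisfies
\[
z'\le-c\,t^{-\frac{32}{m-1}}z^{\frac m{m-1}}.
\]
Let $\gamma:=\frac{m-33}{m-1}$. If $z(t)>0$, integration gives
\[
z(t)^{-\frac1{m-1}}\ge z(t_0)^{-\frac1{m-1}}+c(t^\gamma-t_0^\gamma)\ge c't^\gamma,
\]
where we used the assumption at $t_0$. This is the first bound in \eqref{decay}. The second follows from $\|u\|_5\le C\|u\|_1^{1-4/m}\|u\|_{m+1}^{4/m}$ and $\|u\|_{m+1}\le Ct^{16}$.

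\medskip
\noindent{\bf Step 2.} {\it (Stopping time)} By interpolation, $\|B_0-B_*\|_4\to0$ as $\delta\to0$. Since the velocity determined by $B_*$ vanishes, $\|u(t_0)\|_5\le C\|B_0-B_*\|_4$. Given $t_0$, we may therefore take $\delta$ so small that
\begin{equation}\label{initial}
\|B_0-B_*\|_4\le\frac{\e_0}4,\qquad\|u(t_0)\|_5\le t_0^{-34}.
\end{equation}
Let $\bar t\in(t_0,\infty]$ be the largest time such that the solution exists on $[t_0,\bar t)$ and satisfies there
\begin{equation}\label{stop}
\|B(t)-B_*\|_4<\e_0,\qquad\|u(t)\|_5<t^{-26}.
\end{equation}

\medskip
\noindent{\bf Step 3.} {\it (The stopping time is infinite)} Define $t_{k+1}:=t_k^2$ for $k\ge0$. We have $\|B(t_0)\|_{100}\le t_0^8$. If $t_k<\bar t$ and $\|B(t_k)\|_{100}\le t_k^8$, then Proposition~\ref{growth} with $m=100$ gives
\[
\|B(t)\|_{100}\le t_k^{16}=t_{k+1}^8\qquad\text{for }t\in[t_k,t_{k+1}],\ t<\bar t.
\]
By induction,
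\begin{equation}\label{H100}
\|B(t)\|_{100}\le t^{16}\qquad\text{on }[t_0,\bar t).
\end{equation}
By \eqref{initial}, Step 1 applies with $m=100$ and $A=1$. Thus, for $t<\bar t$,
\begin{equation}\label{improved}
\|u(t)\|_5\le Ct^{-31},\qquad\|B(t)-B_0\|_4\le C\int_{t_0}^t\|u\|_5\|B\|_5\,ds\le Ct_0^{-14},
\end{equation}
with $C$ independent of $t_0$. If $t_0$ is large, these bounds give $\|u(t)\|_5\le\frac12t^{-26}$ and $\|B(t)-B_*\|_4\le\frac12\e_0$. Were $\bar t$ finite, Proposition~\ref{local} would extend the solution, together with \eqref{stop}, beyond $\bar t$. Hence $\bar t=\infty$.

Since $t_0$ may be taken arbitrarily large as $\delta\to0$, the last assertion of the theorem also follows from \eqref{improved}.

\medskip
\noindent{\bf Step 4.} {\it (Higher norms)} We claim that for every $m\ge100$ there is $A_m$ such that
\begin{equation}\label{allm}
\|B(t)\|_m\le A_mt^{16}\qquad\text{for all }t\ge t_0.
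\end{equation}
No further smallness is needed here. For $m=100$ the claim is \eqref{H100}. Assume it for some $m$. Step 1, applied with $A$ large enough, gives \eqref{decay}. Since $\frac{m-37}2>\frac{m+1}4+1$, there is $T\ge\max\{t_0,\tau_{m+1}\}$ such that
\[
\|u(t)\|_5\le t^{-\frac{m+1}4-1}\qquad\text{for }t\ge T.
\]
By \eqref{stop} and \eqref{H100}, Proposition~\ref{growth} applies at order $m+1$ on each interval $[T^{2^k},T^{2^{k+1}}]$. As in Step 3 we obtain $\|B(t)\|_{m+1}\le\|B(T)\|_{m+1}\,t^{16}$ for $t\ge T$. The solution is smooth on $[t_0,T]$, so the claim holds for $m+1$.

\medskip
\noindent{\bf Step 5.} {\it (Convergence)} Now \eqref{decay} holds for every $m$, so $\|u(t)\|_1$ decays faster than any power of $t$. By \eqref{uB}, \eqref{allm} and interpolation, the same is true of every Sobolev norm of $u$, and hence of $\pa_tB=\curl(u\times B)$. Therefore $B(t)$ converges at the rate \eqref{rate} to a smooth field $B_\infty$. This field determines the velocity $0$, so it is an equilibrium. It is strictly stable by Lemma~\ref{persist}.

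Finally, $\int_{t_0}^\infty\|u\|_{C^k}\,dt<\infty$ for all $k$. By Gronwall's lemma, $X(t)$ and $X(t)^{-1}$ are bounded in every $C^k$. Since $\pa_tX=u\circ X$, the flow converges at the rate \eqref{rate} to a deformation $X_\infty$. Passing to the limit in $B(t)=X(t)_\sharp B_0$ completes the proof.
\end{proof}

\section{Smooth equilibria with prescribed topology}\label{sec:static}

If $B$ is admissible, the field line issuing from $(a,0)$ reaches the upper plate at a point $(\phi_B(a),1)$. The diffeomorphism $\phi_B$ of $\T^2$ is the \emph{field line map}. Topologically equivalent admissible fields have the same field line map and the same normal component on $\pa\Om$.

\begin{theorem}[Parker's problem for small displacements]\label{static}
There is $\delta>0$ such that, for every smooth $\zeta:\T^2\to\R^2$ with $\|\zeta\|_{C^{101}}\le\delta$, there is an admissible field $B\in C^\infty(\overline\Om;\R^3)$ satisfying
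\[
\curl B\times B=0\ \text{ in }\Om,\qquad B_3=1\ \text{ on }\{x_3=0\},\qquad\phi_B=\id+\zeta.
\]
\end{theorem}

\begin{proof}
Let $Y(a,x_3):=(a+x_3\zeta(a),x_3)$ and $B_0:=Y_\sharp e_3$. This field is admissible, its vertical component equals $1$ on the lower plate, and $\phi_{B_0}=\id+\zeta$. Moreover, $\|B_0-e_3\|_{100}\le C\delta$. By Remark~\ref{examples} we may apply Theorem~\ref{main} in case (C) with $B_*=e_3$. The field $B:=B_\infty$ has the required properties.
\end{proof}

The same argument works at any amplitude at which a strictly stable equilibrium exists.

\begin{theorem}[Openness]\label{open}
In either case \emph{(I)} or \emph{(C)}, the fields that are topologically equivalent to a smooth strictly stable equilibrium form an open subset of the smooth divergence-free fields, for the $H^{100}$-topology. This subset contains all admissible current-free fields.
\end{theorem}

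\begin{proof}
Let $Y$ be a deformation such that $B_*:=Y_\sharp B$ is a strictly stable equilibrium. If $B'$ is close to $B$ in $H^{100}$, then $Y_\sharp B'$ is close to $B_*$, and Theorem~\ref{main} applies to it. The last assertion follows from Remark~\ref{examples}.
\end{proof}

\begin{remark}
In case (I) with $B_*=e_3$, and for $\delta$ small, the limit $B:=B_\infty$ is the unique minimizer of the energy in its whole topological class. This follows from an argument used by Brenier \cite{Br} for the Euler equations. Let $Y=\id+\eta$ be a deformation and let $P$ be as in Remark~\ref{examples}. Since $\int P\circ Y=\int P$ and $\int B\cdot(B\cdot\nabla\eta)=-\int\nabla P\cdot\eta$,
\[
E(Y_\sharp B)-E(B)=\int\frac12|B\cdot\nabla\eta|^2+P\circ Y-P-\nabla P\cdot\eta
\ge\frac12\|B\cdot\nabla\eta\|_0^2-\frac12\|\nabla^2P\|_\infty\|\eta\|_0^2 .
\]
As $\|\nabla^2P\|_\infty\le C\|B-e_3\|_4$ is small, the right-hand side is positive for $\eta\ne0$ by \eqref{poinc}. Thus no energy can be released by deforming $B$ towards a field with current sheets.
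\end{remark}

\section{Proofs of the auxiliary results}\label{sec:proofs}

\subsection{Local existence and the energy identities}

\begin{proof}[Proof of Proposition~\ref{local}]
Write the first equation of \eqref{MR} as
\[
\pa_tB+u\cdot\nabla B=B\cdot\nabla u-B\Div u.
\]
For a given smooth $u$ vanishing on $\pa\Om$, it is solved by the divergence-free field $X(t)_\sharp B_0$, with no boundary condition. The usual commutator estimate gives
\[
\frac{d}{dt}\|B\|_m\le C_m\big(\|u\|_{C^1}\|B\|_m+\|u\|_{m+1}\|B\|_{C^1}\big).
\]
Define $B^{n+1}$ by solving this equation with the velocity determined by $B^n$. By \eqref{uB} the iterates are bounded in $H^3$ on a time interval depending only on $\|B_0\|_3$. They are then bounded in every $H^m$ on the same interval, since the estimate is linear in the highest norm. The $L^2$-estimate for differences, together with \eqref{stokes} for $k=0$, gives convergence of the iterates and uniqueness. The solution satisfies $\frac d{dt}\|B\|_m\le C_m\|B\|_3^2\|B\|_m$, which implies the continuation criterion.
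\end{proof}

\begin{proof}[Proof of Lemma~\ref{identities}]
The velocity is characterized by
\begin{equation}\label{weak}
\int\nabla u:\nabla\vphi=\int(J\times B)\cdot\vphi\qquad\text{for all }\vphi\in\V.
\end{equation}
Taking $\vphi=u$ we get $\frac d{dt}E(B)=\int J\cdot(u\times B)=-\|\nabla u\|_0^2$. Next we differentiate \eqref{weak} in time. Since $\pa_tB=Q_Bu$, formula \eqref{force} gives $\int\nabla\pa_tu:\nabla\vphi=-W_B(u,\vphi)$. We take again $\vphi=u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{transversal}]
Only case (C) needs a proof. Write $u=u_\perp+\psi B$, where $u_\perp:=|B|^{-2}B\times(u\times B)$ and $\psi\in H^1_0(\Om)$. The right-hand side of \eqref{weak} vanishes for $\vphi=\psi B$. Hence $\|\nabla u\|_0^2=\int\nabla u:\nabla u_\perp$, and so $\|\nabla u\|_0\le\|\nabla u_\perp\|_0\le C\|u\times B\|_1$.
\end{proof}

\subsection{Straightening the field lines}\label{sub:straight}

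Let $B$ be admissible. Define a diffeomorphism of $\overline\Om$ by
\[
\Psi(a,s):=(\Phi_s(a),s),\qquad\pa_s\Phi_s=\frac{B_h}{B_3}(\Phi_s,s),\qquad\Phi_0=\id.
\]
It preserves each horizontal plane, and $B\circ\Psi=\kappa\,\nabla\Psi\,e_3$ with $\kappa:=B_3\circ\Psi$. Set $G:=\nabla\Psi/\det\nabla\Psi$. The map $w\mapsto\xi:=\Psi_\sharp w$, that is, $\xi\circ\Psi=Gw$, is an isomorphism of $\V$. The transformation rules for the cross product and the curl give
\begin{equation}\label{transf}
\begin{split}
(\xi\times B)\circ\Psi&=\kappa\,(\nabla\Psi)^{-T}(w\times e_3),\\
(Q_B\xi)\circ\Psi&=G\curl(\kappa\,w\times e_3)=G\big(\kappa\,Q_{e_3}w+\nabla\kappa\times(w\times e_3)\big).
\end{split}
\end{equation}
Introduce the constant coefficient operator
\[
Dw:=(Q_{e_3}w,\Pi_{e_3}w).
\]
By \eqref{transf}, $(Q_B\xi,\Pi_B\xi)\circ\Psi$ is obtained from $Dw$ by multiplication with an invertible matrix. In particular,
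\begin{equation}\label{equiv}
C^{-1}\|Dw\|_0\le\|Q_B\xi\|_0+\|\Pi_B\xi\|_0\le C\|Dw\|_0,
\end{equation}
with $C$ depending only on $\|B\|_{C^2}$ and $\min B_3$. In both cases, $K_B\times\vphi$ is pointwise a linear function of $\Pi_B\vphi$. Hence, for $\xi=\Psi_\sharp w$ and $\vphi=\Psi_\sharp\psi$,
\begin{equation}\label{forms}
\begin{split}
\int\nabla\xi:\nabla\vphi&=a(w,\psi):=\int\mathbf a\,(w,\nabla w)\cdot(\psi,\nabla\psi),\\
\widetilde W_B(\xi,\vphi)&=b(w,\psi):=\int\mathbf b\,Dw\cdot D\psi .
\end{split}
\end{equation}
The matrix $\mathbf a$ is a smooth function of $\nabla\Psi$ and $\nabla^2\Psi$. The matrix $\mathbf b$ is a smooth function of $\nabla\Psi$, $B\circ\Psi$ and $(\nabla B)\circ\Psi$.

\begin{proof}[Proof of Lemma~\ref{persist}]
For $B=B_*$, Young's inequality gives
\[
W_B(\xi,\xi)=\widetilde W_B(\xi,\xi)\ge\tfrac12\|Q_B\xi\|_0^2-C\|\Pi_B\xi\|_0^2.
\]
Together with Definition~\ref{def:stable} and \eqref{equiv}, this shows that
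\begin{equation}\label{coer}
b(w,w)\ge c\|Dw\|_0^2\qquad\text{for all }w\in\V.
\end{equation}
Neither $D$ nor $\V$ depends on $B$, while $\mathbf b\in L^\infty$ depends continuously on $B\in C^2$. Since $H^4\subset C^2$, inequality \eqref{coer} persists, with $c/2$, in an $H^4$-neighborhood of $B_*$. We conclude by \eqref{equiv}.
\end{proof}

\subsection{The frozen linear flow}

\begin{proof}[Proof of Proposition~\ref{linear}]
We drop the subscript $B$, complexify all spaces, and use the norm
\[
\tn\xi:=\sum_{j=0}^m\mu^{-j}\|\xi\|_{j+1}.
\]
By interpolation, $\mu^m\tn\xi$ is equivalent to $\|\xi\|_{m+1}+\mu^m\|\xi\|_1$, uniformly in $\mu$.

Call a function $c$ a \emph{coefficient} if $\|c\|_{C^j}\le C\mu^j$ for $0\le j\le m$. By the Sobolev embedding, $B$, $\nabla B$, $\nabla^2B$ and $K$ are coefficients. Differentiating the equation for $\Phi_s$ and using Gronwall's lemma, we find inductively that $\|\Psi^{\pm1}\|_{C^{2+j}}\le C\mu^j$ for $j\le m$. Hence $\mathbf a$, $\mathbf b$ and the matrices in \eqref{transf} are coefficients too.

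\medskip
\noindent{\bf Step 1.} {\it (Elliptic estimates)} Let $\xi\in H^{m+1}\cap H^1_0$, $q:=Q\xi$ and $y:=L\xi$. By \eqref{defL} there is a pressure $\pi$ such that
\begin{equation}\label{eqy}
\Delta y-\nabla\pi=\curl q\times B+K\times q=\Div(\sigma'(B)q)+(K-J)\times q.
\end{equation}
For $0\le k\le m$ set
\[
[g]_k:=\sum_{i\le k,\ i+j\le m}\mu^{-i-j}\|\nabla^i\nabla_h^jg\|_0 .
\]
Horizontal derivatives preserve the boundary condition and the constraint on the divergence. Applying \eqref{stokes} to the horizontal derivatives of \eqref{eqy}, we get
\begin{equation}\label{aniso}
[y]_k+[\nabla y]_k+[\pi]_k\le C[q]_k .
\end{equation}
In particular,
\begin{equation}\label{Lbounded}
\tn{L\xi}\le C[q]_m\le C_2\tn\xi.
\end{equation}

In Steps 2 and 3 we assume that $\xi\in H^{m+1}\cap\V$ and
\begin{equation}\label{res}
\lambda\xi+L\xi=f,\qquad\operatorname{Re}\lambda>0.
\end{equation}

\medskip
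\noindent{\bf Step 2.} {\it (Horizontal derivatives)} Write $\xi=\Psi_\sharp w$ and $f=\Psi_\sharp\tilde f$. By \eqref{forms}, equation \eqref{res} becomes
\begin{equation}\label{resw}
\lambda a(w,\psi)+b(w,\psi)=a(\tilde f,\psi)\qquad\text{for all }\psi\in\V.
\end{equation}
Let $N(\psi)^2:=|\lambda|\|\psi\|_1^2+\|D\psi\|_0^2$. We have
\begin{equation}\label{Ncoer}
N(\psi)^2\le C\,|\lambda a(\psi,\bar\psi)+b(\psi,\bar\psi)|\qquad\text{for all }\psi\in\V.
\end{equation}
Indeed, $a(\psi,\bar\psi)$ is real and comparable with $\|\psi\|_1^2$. By \eqref{coer}, the real part of $\lambda a(\psi,\bar\psi)+b(\psi,\bar\psi)$ controls $\|D\psi\|_0^2$, and hence $|b(\psi,\bar\psi)|$. The triangle inequality then bounds $|\lambda|a(\psi,\bar\psi)$.

Let $\pa^\alpha$ be a horizontal derivative with $|\alpha|\le m$. It commutes with $D$, and $\pa^\alpha w\in\V$. We test \eqref{resw} with $\pa^\alpha\psi$, for $\psi\in\V$ smooth in the horizontal variables, and integrate by parts. By the Leibniz rule,
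\[
|\lambda a(\pa^\alpha w,\psi)+b(\pa^\alpha w,\psi)|
\le C\Big(\sum_{\beta<\alpha}\mu^{|\alpha|-|\beta|}N(\pa^\beta w)+|\lambda|^{-1/2}\mu^{|\alpha|}\tn f\Big)N(\psi).
\]
By horizontal mollification this holds for all $\psi\in\V$. We choose $\psi=\overline{\pa^\alpha w}$ and use \eqref{Ncoer}. Induction on $|\alpha|$ gives
\[
\mu^{-|\alpha|}N(\pa^\alpha w)\le C|\lambda|^{-1/2}\tn f.
\]
Since $\Psi$ preserves horizontal planes, \eqref{transf} expresses the horizontal derivatives of $q$ through those of $Dw$. Therefore
\begin{equation}\label{q0}
[q]_0\le C|\lambda|^{-1/2}\tn f.
\end{equation}

\medskip
\noindent{\bf Step 3.} {\it (Vertical derivatives)} We return to the original coordinates. Denote by $\mathcal L$ any linear combination, with coefficients in the above sense, of the components of
\[
y,\quad\nabla y,\quad q,\quad\nabla_h\nabla y,\quad\nabla_h\pi,\quad\nabla_hq.
\]
By \eqref{QW},
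\[
\pa_3(Qy)_h=B_3\,\pa_3^2y_h-B_h\,\pa_3^2y_3+\mathcal L.
\]
Since $(\curl q\times B)_i=\sum_jB_j(\pa_jq_i-\pa_iq_j)$, the horizontal part of \eqref{eqy} reads
\[
\pa_3^2y_h=B_3\,\pa_3q_h+\mathcal L.
\]
In case (I), the constraint $\Div y=0$ gives $\pa_3^2y_3=\mathcal L$. In case (C), the vertical part of \eqref{eqy} gives $\pa_3^2y_3=-B_h\cdot\pa_3q_h+\mathcal L$. Applying $Q$ to \eqref{res} we have $\lambda q+Qy=Qf$. Recalling that $\Div q=0$, we arrive at
\begin{equation}\label{normal}
(\lambda+\mathbf m)\,\pa_3q_h=\pa_3(Qf)_h+\mathcal L,\qquad\pa_3q_3=-\Div_hq_h,
\end{equation}
where $\mathbf m:=B_3^2I$ in case (I) and $\mathbf m:=B_3^2I+B_h\otimes B_h$ in case (C).

The matrix $\mathbf m$ is symmetric and $\mathbf m\ge c_0^2I$. Hence $(\lambda+\mathbf m)^{-1}$ is a coefficient, uniformly for $\operatorname{Re}\lambda>0$. We solve \eqref{normal} for $\pa_3q$ and apply $\mu^{-i-j-1}\nabla^i\nabla_h^j$, with $i\le k$ and $i+j\le m-1$. By \eqref{aniso},
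\[
[q]_{k+1}\le C\big([q]_k+\tn f\big)\qquad\text{for }0\le k<m.
\]
Together with \eqref{q0} and \eqref{Lbounded}, this gives $\tn{L\xi}\le C(1+|\lambda|^{-1/2})\tn f$. By \eqref{res} we conclude that
\begin{equation}\label{resolvent}
\tn\xi\le C\big(|\lambda|^{-1}+|\lambda|^{-3/2}\big)\tn f.
\end{equation}

\medskip
\noindent{\bf Step 4.} {\it (Conclusion)} The spectrum of $-L$ on $H^{m+1}\cap\V$ lies in $\{|\lambda|\le C_2\}$. It does not meet $\{\operatorname{Re}\lambda>0\}$. Otherwise this half-plane would contain a boundary point of the spectrum, which is an approximate eigenvalue, and this contradicts \eqref{resolvent}. We may thus write
\[
e^{-tL}=\frac1{2\pi i}\oint e^{\lambda t}(\lambda+L)^{-1}\,d\lambda,
\]
integrating over the boundary of $\{|\lambda|<C_2+2,\ \operatorname{Re}\lambda<(1+t)^{-1}\}$. We use the Neumann series on the arc and \eqref{resolvent} on the segment. This gives
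\[
\tn{e^{-tL}\xi}\le C(1+t)^{3/2}\tn\xi\qquad\text{for }\xi\in H^{m+1}\cap\V.
\]
For general $\xi\in H^{m+1}\cap H^1_0$ we have $L\xi\in\V$ and $e^{-tL}\xi=\xi-\int_0^te^{-sL}L\xi\,ds$. This costs one more power of $1+t$ and proves the proposition.
\end{proof}

\subsection{Growth of high norms}

We need smoothing operators $S_\mu$, $\mu\ge1$, which preserve the condition $\Div B=0$ and satisfy, for divergence-free $B$ and all $k\ge1$, $j\ge0$,
\begin{equation}\label{smoothing}
\|S_\mu B\|_{k+j}\le C\mu^j\|B\|_k,\qquad\|B-S_\mu B\|_k\le C\mu^{-j}\|B\|_{k+j}.
\end{equation}
To construct them, extend $B$ to $\T^2\times\R$ by an operator that is bounded on every $H^k$, cut off the frequencies larger than $\mu$, and restrict to $\Om$. Then apply $I-\nabla\Delta_D^{-1}\Div$, where $\Delta_D$ is the Dirichlet Laplacian. This last operator is bounded on every $H^k$ and is a projection onto the divergence-free fields.

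\begin{proof}[Proof of Proposition~\ref{growth}]
In this proof constants depend only on $m$ and $B_*$, and $T$ is taken large in terms of them. We set
\[
\mu:=T^{1/4},\qquad B^0:=B(T),\qquad\beta:=\|B^0\|_m .
\]
Note that $\beta\ge c>0$, because $B^0_3\ge c_0$, and that $\mu^{-m}\le T^{-25}$.

\medskip
\noindent{\bf Step 1.} {\it (The frozen field)} Let $\bar B:=S_\mu B^0$. By \eqref{smoothing},
\begin{equation}\label{Bbar}
\|\bar B-B^0\|_4\le C\mu^{-96}T^{16}=CT^{-8},\qquad\|\bar B\|_m\le C\beta,\qquad\|\bar B\|_{4+j}\le C\mu^j\quad(j\le m).
\end{equation}
Thus Proposition~\ref{linear} applies to $L:=L_{\bar B}$.

Let $\bar J$, $\bar u$, $\bar p$ be the current, velocity and pressure determined by $\bar B$, and let $\bar K:=K_{\bar B}$. Set
\[
\bar\Theta:=\sigma(\bar B)-\bar pI,\qquad\bar f:=\Div\bar\Theta=-\Delta\bar u.
\]
By \eqref{Bbar} we have $\|\bar u-u(T)\|_5+\|\bar p-p(T)\|_4\le CT^{-8}$. Using also $\|u(T)\|_5\le T^{-26}$, \eqref{uB} and \eqref{JK}, we get
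\begin{equation}\label{fbar}
\|\bar f\|_\infty+\|\bar J-\bar K\|_\infty\le CT^{-8},\qquad
\|\bar f\|_m+\|\bar J-\bar K\|_m\le C\mu^m,\qquad\|\bar p\|_m\le C\beta.
\end{equation}

\medskip
\noindent{\bf Step 2.} {\it (Lagrangian variables)} Let $X=\id+\eta$ be the flow of $u$ with $\eta(T)=0$, and set
\[
F:=\nabla X,\qquad v:=\pa_t\eta=u\circ X,\qquad\pi:=p\circ X.
\]
Both $\eta$ and $v$ vanish on $\pa\Om$. The assumed decay of $u$ gives, on $[T,T']$,
\begin{equation}\label{low}
\|\eta\|_{C^1}+\|v\|_{C^1}+\|B(t)-B^0\|_2\le C\mu^{-m}.
\end{equation}
Since $\nabla p$ is bounded and $\|p(t)-p(T)\|_\infty\le C\|B(t)-B^0\|_2$, it follows that
\begin{equation}\label{lowp}
\|\pi-\bar p\|_\infty\le CT^{-8}.
\end{equation}
Let $\Gamma(t):=\beta+\|\eta(t)\|_{m+1}$. From $B(t)\circ X=FB^0/\det F$, together with \eqref{moser} and \eqref{uB}, we obtain
\begin{equation}\label{high}
\|B(t)\|_m+\|v(t)\|_{m+1}+\|\pi(t)\|_m\le C\,\Gamma(t).
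\end{equation}

\medskip
\noindent{\bf Step 3.} {\it (Comparison with the frozen flow)} We claim that $R:=\pa_t\eta+L\eta$ satisfies
\begin{equation}\label{R}
\|R\|_{m+1}+\mu^m\|R\|_1\le C\big(\beta+T^{-8}\Gamma\big).
\end{equation}
The operator $L$ is bounded on $H^1_0$, uniformly in $T$. Hence $\mu^m\|R\|_1\le C$ by \eqref{low}, and it remains to estimate $\|R\|_{m+1}$.

Define
\[
\mathcal S(F,B,p):=\big(\sigma(FB/\det F)-pI\big)\cof F.
\]
By the Piola identity, the equation $\Div(\nabla u-pI+\sigma(B))=0$ becomes
\[
\Div\big(\nabla v\,F^{-1}\cof F+\mathcal S(F,B^0,\pi)\big)=0.
\]
We rewrite it as
\begin{equation}\label{lagr}
-\Delta v+\nabla\pi=\Div\big(\sigma(B^0)+\pa_F\mathcal S(I,\bar B,\bar p)\nabla\eta+\mathcal R\big),
\end{equation}
where
\[
\mathcal R:=\nabla v\,(F^{-1}\cof F-I)+\Big(\int_0^1\pa_F\mathcal S(I+s\nabla\eta,B^0,\pi)\,ds-\pa_F\mathcal S(I,\bar B,\bar p)\Big)\nabla\eta.
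\]
Each term of $\mathcal R$ is a product of two factors. By \eqref{Bbar}--\eqref{high} and \eqref{moser}, each factor is bounded by $CT^{-8}$ in $L^\infty$ and by $C\Gamma$ in $H^m$. In case (I) the same is true of the product
\[
\Div R=\Div v=\tr\big(\nabla v\,(I-F^{-1})\big).
\]
Therefore
\begin{equation}\label{rem}
\|\mathcal R\|_m\le CT^{-8}\Gamma,\qquad\text{and in case (I)}\quad\|\Div R\|_m\le CT^{-8}\Gamma.
\end{equation}

We next identify the linear term in \eqref{lagr}. Let $q:=Q_{\bar B}\eta$. Since $\bar B\cdot\nabla\eta-\bar B\Div\eta=q+\eta\cdot\nabla\bar B$,
\[
\pa_F\mathcal S(I,\bar B,\bar p)\nabla\eta=\sigma'(\bar B)q+(\eta\cdot\nabla\bar p)I+\eta\cdot\nabla\bar\Theta+\bar\Theta\Div\eta-\bar\Theta(\nabla\eta)^T.
\]
With summation over repeated indices, the divergence of the last three terms has components
\[
\pa_j\pa_k(\eta_k\bar\Theta_{ij})-\pa_j(\bar\Theta_{ik}\pa_k\eta_j)=\pa_k(\bar f_i\eta_k).
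\]
Subtracting from \eqref{lagr} the equation \eqref{eqy} for $y=L\eta$, we find that for some pressure $\pi'$
\[
-\Delta R+\nabla\pi'=\Div\big(\sigma(B^0)+\mathcal R+\bar f\otimes\eta\big)+(\bar J-\bar K)\times q.
\]
Here $\|\sigma(B^0)\|_m\le C\beta$. Moreover, $\|q\|_\infty\le C\mu^{-m}$ and $\|q\|_{m-1}\le C\|\eta\times\bar B\|_m\le C\Gamma$. Thus \eqref{moser}, \eqref{fbar} and \eqref{low} give
\[
\|\bar f\otimes\eta\|_m+\|(\bar J-\bar K)\times q\|_{m-1}\le C\big(T^{-8}\Gamma+1\big).
\]
The claim \eqref{R} now follows from \eqref{stokes} and \eqref{rem}.

\medskip
\noindent{\bf Step 4.} {\it (Conclusion)} By Duhamel's formula, $\eta(t)=\int_T^te^{-(t-s)L}R(s)\,ds$. The time interval has length at most $T^2$, so Proposition~\ref{linear} and \eqref{R} yield
\[
\sup_{[T,T']}\Gamma\le\beta+CT^7\Big(\beta+T^{-8}\sup_{[T,T']}\Gamma\Big).
\]
The supremum is finite because the solution is smooth. For $T$ large the last term can be absorbed, and then $\sup\Gamma\le CT^7\beta$. By \eqref{high},
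\[
\|B(t)\|_m\le CT^7\beta\le T^8\|B(T)\|_m\qquad\text{for all }t\in[T,T'],
\]
provided that $\tau_m$ is large enough.
\end{proof}

\end{document}
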